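\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.8cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\gA}{\mathfrak{A}}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\begin{document}
\title{Localization at low energy density for the\\ Anderson chain with an interacting impurity}
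\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study an infinite gas of lattice fermions with Hamiltonian
\[
H=\dd\Gamma(h-\mu)+W,
\]
where $h$ is the Anderson operator on $\ell^2(\zz)$ and $W$ is a local interaction, which may involve an impurity spin. The disorder can be arbitrarily weak and the interaction arbitrarily strong.

We show that localization persists for all times if the energy density above the Fermi sea is below a positive threshold independent of $W$. For spinless fermions, almost surely $H$ has pure point spectrum and exponentially localized dynamics in every Fock sector below the threshold. For fermions with spin, and in particular for the Kondo model, the same holds in the sector of the Fermi sea. As a consequence of the dynamical bounds, return to equilibrium fails on a whole interval of positive temperatures.

The proofs rest on a {\em small denominator estimate} for integer combinations of a positive fraction of the eigenvalues of $h$ in a box, valid at any disorder.
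\end{abstract}

\section{Introduction}
\subsection{The Anderson chain with an interacting impurity}
The {\em Anderson chain} describes independent fermions on $\zz$ with one-particle energy
\begin{equation}\label{h}
(hu)(x)=u(x+1)+u(x-1)+v_xu(x),
\end{equation}
where the $v_x$ are i.i.d.\ random variables. However weak the disorder, the eigenfunctions of $h$, or {\em orbitals}, decay exponentially \cite{KS}, so the gas neither conducts nor relaxes. Whether this survives interactions at positive density is the problem of {\em many-body localization}. It was argued in \cite{BAA}, \cite{GMP} that it does below a critical temperature.

The main known mechanism working against localization is the {\em avalanche} of De Roeck and Huveneers \cite{DHu}, in which a single interacting region acts as a bath and absorbs the surrounding orbitals one after the other. The coupling to an orbital at distance $R$ is of order $\e^{-R/\xi}$, where $\xi$ is the localization length, while the level spacing of the bath is exponentially small in its entropy. At weak disorder and high temperature, one local interaction is therefore expected to thermalize the whole chain. The same comparison predicts that the avalanche stops when the energy density is small. Such a {\em many-body mobility edge} was found by heuristic and numerical arguments in \cite{PSVZ} for a toy model, the quantum sun model.

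Concerning rigorous results, local or sparse interactions added to the Anderson chain are known to give slow propagation, see \cite{NR} and the logarithmic light cones of \cite{TB1}, \cite{TB2}. A logarithmic light cone controls the distance $R$ up to times exponential in $R$. This is the time scale of the avalanche itself, which is thus not excluded.

Localization for all times was proved for the quantum sun model by De Roeck and Hannani \cite{DHa}. In that model the orbitals are replaced by spins with independent energies and couplings $\alpha^R$, and the result requires $\alpha<1/8$, that is a short localization length. For chains interacting at every site, the results of \cite{I}, \cite{Bal} require strong disorder, together with a hypothesis on level spacings or a suitable distribution of weak links. Other results concern a fixed number of particles \cite{AW}, \cite{CS} or a fixed interval of total energy \cite{EK}, hence zero energy density.

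\medskip

In this paper we prove the localized half of the above prediction for the Anderson chain itself. We consider
\[
H=\dd\Gamma(h-\mu)+W,
\]
where $\mu$ is the Fermi energy and $W$ is any selfadjoint polynomial in finitely many creation and annihilation operators, with matrix coefficients. The only assumption on the disorder is that $v_0$ has a bounded density with compact support. We show that there is a positive energy density, independent of $W$ and $\mu$, below which the occupation numbers of distant orbitals stay frozen for all times. To our knowledge, localization for all times had not been proved for such models at weak disorder and positive energy density.

\subsection{Content of the paper}
The many-body part of the argument is short. As in \cite{DHa}, one compares the coupling to distant orbitals with the energy mismatch of all possible transitions and applies the Borel--Cantelli lemma. At low energy density, the energy in a box of size $R$ controls the number of excited orbitals, so a transition changes at most $sR$ of them, with $s$ small.

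The difficulty is that the mismatch contains a combination $\sum_j\sigma_jE_j$ of up to $sR$ eigenvalues of $h$, and these are strongly dependent at weak disorder. Combinations of a fixed number of eigenvalues were studied in \cite{FKS}, \cite{LW}, and correlations of two eigenvalues in \cite{K}. The method of \cite{DHP} applies to square roots of eigenvalues. We need a bound for an extensive number of terms, with a failure probability that is exponentially small in $R$.

The gradient of $\sum_j\sigma_jE_j$ with respect to the potential is $\sum_j\sigma_j\varphi_j(x)^2$, where $\varphi_j$ are the orbitals, and we do not know how to exclude cancellations in this sum. We use the Hessian instead. One of its off-diagonal blocks is approximately a product of three matrices. The outer two have few small singular values, the middle one has many large ones, and a rank inequality prevents the product from being small.

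\medskip

Sect.~\ref{prep} contains known results on the Anderson model and four elementary lemmas, which are proved in Appendix~\ref{app}. The model is defined in Sect.~\ref{main}. The main results, Thms.~\ref{loc} and \ref{thermal}, are stated there and deduced from an estimate at a single scale, Prop.~\ref{onescale}.

In Sect.~\ref{squares} we count the small singular values of a matrix formed from squares of solutions of the eigenvalue equation. This is used in Sect.~\ref{denom} to prove the small denominator estimate, Thm.~\ref{sd}. Finally Prop.~\ref{onescale} is proved in Sect.~\ref{scale}.

\section{Preparations}\label{prep}
\subsection{Notation}
The variables $v_x$ in (\ref{h}) are i.i.d.\ with a bounded, compactly supported density $\rho$. We set $M=2+\max\{|t|: t\in\supp\rho\}$. For a finite interval $I\subset\zz$, the restriction $h_I=\one_Ih\one_I$ to $\ell^2(I)$ has simple spectrum contained in $[-M,M]$. We write $\partial_x=\partial/\partial v_x$.

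The number $N\ge1$ of spin components is fixed. Positive constants $c,C,c_i,C_i$ depend only on $\rho$ and $N$. The scale $R$ is always a power of $2$. ``For $R$ large'' means beyond a threshold that may depend on the sample $v$ and on the parameters fixed beforehand. For $1\le k\le R$ we set
\[
\Phi(k):=k\ln(\e R/k),\quad\hbox{so that}\quad \max(k,\ln R)\le\Phi(k)\le2\sqrt{kR}.
\]
We recall that a set of at most $n$ elements has at most $(\e n/m)^m$ subsets of cardinality $\le m$, for $0<m\le n$.

\subsection{The Anderson model}
The first statement below follows from \cite{KS} and \cite[Sect.~7]{DJLS}. The second is the generalized Minami estimate of \cite{BHS}, \cite{GV}.

\begin{theorem}\label{known}
i) There exists $\gamma>0$, depending only on $\rho$, such that almost surely $h$ has an orthonormal basis of real eigenfunctions $(\varphi_j)_{j\in J}$, with eigenvalues $E_j$ and centers $x_j\in\zz$, satisfying for every $\varepsilon>0$
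\[
|\varphi_j(x)|\le C(\varepsilon,v)\,\e^{\varepsilon|x_j|-4\gamma|x-x_j|},\quad j\in J,\ x\in\zz.
\]
ii) For a finite interval $I\subset\zz$, an interval $\Delta\subset\rr$ and $m\ge1$,
\[
\PP\{\#(\spec h_I\cap\Delta)\ge m\}\le(\pi\|\rho\|_\infty|\Delta|\,\#I)^m/m!.
\]
\end{theorem}

We set $J_R=\{j:|x_j|\le R\}$ and denote by $\Pi_R$ the projection on the span of the $\varphi_j$, $j\in J_R$. By {\it i)}, for each $\theta>0$ and $R$ large,
\begin{equation}\label{tail}
\|\one_{\{|x-x_j|\ge\ell\}}\varphi_j\|\le\e^{-3\gamma\ell},\quad j\in J_{2R},\ \ell\ge\theta R.
\end{equation}
Since $\sum_j\|\one_{[-2R,2R]}\varphi_j\|^2=4R+1$, it follows that $\#J_R\le5R$ for $R$ large. Summing over $j$ we then get, for $R$ large,
\begin{equation}\label{proj}
\|(\one-\Pi_R)\delta_x\|\le\e^{-2\gamma R}\ \hbox{ for fixed }x,\qquad
\|\Pi_R\delta_x\|\le\e^{-2\gamma R}\ \hbox{ for all }|x|\ge2R.
\end{equation}

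\subsection{Finite volume approximation}
\begin{definition}
A finite set $S\subset[-M,M]$ is {\em $R$-regular} if for each $m\ge1$, any $m+1$ points of $S$ have diameter at least $c_0(m/R)^4$.
\end{definition}

The constant $c_0\le1$ is fixed by the next lemma. Let $\mathcal I_R$ consist of the intervals $[-R,R]$, $[-3R,X]$ and $[-X,3R]$ with $R\le X\le3R$.

\begin{lemma}\label{regular}
If $c_0$ is small enough, then almost surely for $R$ large, $\spec h_I$ is $R$-regular for all $I\in\mathcal I_R$.
\end{lemma}

\begin{lemma}\label{match}
Let $\theta>0$. Almost surely for $R$ large, the following holds for all $I\in\mathcal I_R$ and $\ell\ge\theta R$. To the indices $j\in J_{2R}$ with $\dist(x_j,\zz\setminus I)\ge\ell$ one can associate distinct eigenvalues $E_j^I$ of $h_I$, with real normalized eigenvectors $\varphi_j^I$, such that
\[
|E_j^I-E_j|+\|\varphi_j^I-\varphi_j\|\le\e^{-2\gamma\ell}.
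\]
\end{lemma}

In an $R$-regular set, the $m$-th closest point to a given point is at distance at least $\frac12c_0(m/R)^4$. Hence if $S$ is $R$-regular with $k\le R$ elements, then
\begin{equation}\label{vdm}
\prod_{E'\in S\setminus\{E\}}|E-E'|\ge(c_0/2)^k(k!/R^k)^4\ge\e^{-C\Phi(k)},\quad E\in S.
\end{equation}

\subsection{Two inequalities}
The first lemma is an estimate of Cartan type; see \cite{Bo} for the use of such estimates in place of Wegner's. The second is a variant of the Davis--Kahan theorem \cite{DK}.

\begin{lemma}\label{cartan}
Let $f$ be a polynomial on $\rr^n$ of degree at most $q\ge1$ in each variable, and let $w^*\in[-M-3,M+3]^n$ with $f(w^*)\ne0$. If $w_1,\dots,w_n$ are i.i.d.\ with density $\rho$, then
\[
\PP\{|f(w)|\le\e^{-t}|f(w^*)|\}\le C^n\e^{-t/(2q)},\quad t>0.
\]
\end{lemma}

\begin{lemma}\label{twoproj}
Let $H'$ be selfadjoint and $H=H'+V$ with $V$ bounded and selfadjoint. Let $P,Q$ be orthogonal projections commuting with $H'$. Assume that the spectra of $H'$ on the ranges of $P$ and $Q$ are finite sets at distance at least $\delta>0$. Then
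\[
\sup_{t\in\rr}\|Q\e^{-\ii tH}P\|\le C\|V\|/\delta.
\]
\end{lemma}

\section{The impurity model and the main results}\label{main}
\subsection{The model}
The algebra of observables is $\gA=M_d(\cc)\otimes{\rm CAR}(\ell^2(\zz)\otimes\cc^N)$, where $M_d(\cc)$, $d\ge1$, describes the impurity. The creation and annihilation operators are $a_p^*(f)$, $a_p(f)$ for $f\in\ell^2(\zz)$ and $1\le p\le N$.

An element $B\in\gA$ is {\em local} if it is a polynomial in the $a_p^\sharp(\delta_x)$ with coefficients in $M_d(\cc)$. Writing $B$ in Wick order and replacing each $\delta_x$ by $\Pi_R\delta_x$, we obtain its {\em truncation} $B_R$. Truncation commutes with taking adjoints, and by (\ref{proj})
\begin{equation}\label{trunc}
\|B-B_R\|=O(\e^{-2\gamma R}).
\end{equation}

We fix a deterministic $\mu\in\rr$ and a deterministic, local, selfadjoint $W\in\gA$. The {\em dynamics} $\tau^t$ is the perturbation by $W$ of the free dynamics, which is trivial on $M_d(\cc)$ and maps $a_p(f)$ to $a_p(\e^{\ii t(h-\mu)}f)$; see \cite[Sect.~5.4.1]{BR}. Examples are one interacting bond ($N=d=1$), a Hubbard repulsion on finitely many sites ($N=2$, $d=1$) and the Kondo model ($N=d=2$). We do not assume that $W$ conserves the particle number.

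The {\em occupation number} of the orbital $j$ is $n_j=\sum_pa_p^*(\varphi_j)a_p(\varphi_j)$. Its value in the Fermi sea is $n_j^{\rm F}=N$ if $E_j<\mu$ and $n_j^{\rm F}=0$ otherwise. The {\em excitation energy} at scale $R$ is
\[
K_R:=\sum_{j\in J_R}(E_j-\mu)(n_j-n_j^{\rm F})=\sum_{j\in J_R}|E_j-\mu|\,|n_j-n_j^{\rm F}|.
\]

\medskip
\noindent{\bf Fock sectors.}
A {\em configuration} is an element $\eta\in\{0,1\}^{J\times\{1,\dots,N\}}$. We write $n_j(\eta)$ and $K_R(\eta)$ for the corresponding values of $n_j$ and $K_R$, and define the {\em energy density}
\[
\epsilon(\eta):=\limsup_{R\to\infty}K_R(\eta)/R.
\]
Let $\mathcal F_\eta$ be the GNS space of the pure quasi-free state with occupations $\eta$, and $\Omega_\eta$ its cyclic vector. It has an orthonormal basis indexed by the configurations that differ from $\eta$ at finitely many places. The algebra $\gA$ acts on $\cH_\eta=\cc^d\otimes\mathcal F_\eta$, and $\tau^t$ is implemented by the selfadjoint operator
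\[
H_\eta:=H_{0,\eta}+W,\qquad H_{0,\eta}:=\sum_{j\in J}(E_j-\mu)(n_j-n_j(\eta)),
\]
where $H_{0,\eta}$ is diagonal in this basis. We denote by $\cH_\eta^{\rm fin}$ the finite linear combinations of basis vectors with coefficients in $\cc^d$, and by $P_R$ the projection on
\[
\{\psi\in\cH_\eta:\ n_j\psi=n_j(\eta)\psi\ \hbox{ for all }j\notin J_R\}.
\]
The projections $P_R$ increase strongly to $\one$.

\medskip
\noindent{\bf Thermal states.}
For $0<\beta<\infty$, let $\omega_\beta$ be the product of the normalized trace on $M_d(\cc)$ and the gauge invariant quasi-free state with density $(1+\e^{\beta(h-\mu)})^{-1}$. Its perturbation by $W$ is a $\beta$-KMS state $\omega_\beta^W$ for $\tau^t$, which has the same normal states as $\omega_\beta$ \cite[Sect.~5.4.1]{BR}. Away from the impurity, the densities and currents of charge and energy are linear combinations of the observables
\[
O_{xy}:=\sum_pa_p^*(\delta_x)a_p(\delta_y).
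\]

\subsection{Results}
\begin{theorem}[Localization]\label{loc}
There exist $\epsilon_0,c>0$, depending only on $\rho$ and $N$, such that for any $d$, $\mu$ and $W$, the following holds almost surely, simultaneously for all $\eta$ with $\epsilon(\eta)<\epsilon_0$.

i) For each $\psi\in\cH_\eta^{\rm fin}$,
\[
\sup_{t\in\rr}\|(\one-P_R)\e^{-\ii tH_\eta}\psi\|=O(\e^{-cR}).
\]

ii) Assume that $n_j(\eta)\in\{0,N\}$ for all but finitely many $j$, which is automatic if $N=1$ or if $\eta$ is the Fermi sea. Then $H_\eta$ has pure point spectrum, with an orthonormal basis of eigenvectors $\Psi$ each satisfying $\|(\one-P_R)\Psi\|=O(\e^{-cR})$.
\end{theorem}

\begin{theorem}[No return to equilibrium]\label{thermal}
There exist $\beta_0,c>0$, depending only on $\rho$ and $N$, such that for any $d$, $\mu$ and $W$, the following holds almost surely for all $\beta\ge\beta_0$.

i) As $|x_j|\to\infty$,
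\[
\sup_{t\in\rr}\omega_\beta\big((\tau^t(n_j)-n_j)^2\big)=O(\e^{-c|x_j|}).
\]

ii) For each local unitary $U$,
\[
\sup_{t\in\rr}|\omega_\beta(U^*\tau^t(O_{xy})U)-\omega_\beta(O_{xy})|=O(\e^{-c\min(|x|,|y|)}).
\]

iii) There exist an $\omega_\beta^W$-normal state $\omega$ and $B\in\gA$ such that $T^{-1}\int_0^T\omega(\tau^t(B))\dd t$ does not converge to $\omega_\beta^W(B)$ as $T\to\infty$.
\end{theorem}

The implied constants depend on the sample and on the other data.

\begin{remark}
The Fermi sea has $\epsilon(\eta)=0$. In its sector the spectrum is therefore pure point at all energies, for every $N$. For example the correlation functions of a Kondo spin in this sector are almost periodic in time, at any coupling and any disorder.
\end{remark}

\begin{remark}
The exceptional null set must depend on $W$. Already for $W=\lambda a^*_1(\delta_0)a_1(\delta_0)$ and a typical fixed sample, singular continuous spectrum occurs for a dense set of $\lambda$ \cite{DMS}.
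\end{remark}

\begin{remark}
Our value of $\epsilon_0$ is not meant to be sharp, and we prove nothing above it. For $N\ge2$, the spins of partially filled orbitals can be rotated at no cost in energy. Our estimates control the charges $n_j$ but not these spins, which explains the assumption in Thm.~\ref{loc} ii).
\end{remark}

Both theorems follow from the next proposition, proved in Sect.~\ref{scale}.

\begin{proposition}\label{onescale}
There exist $\epsilon_0,c>0$, depending only on $\rho$ and $N$, such that for any $d$, $\mu$ and $W$, almost surely for $R$ large,
\[
\sup_\eta\,\sup_{t\in\rr}\big\|(P_{2R}-P_R)\e^{-\ii tH_\eta}P_R\one_{[0,3\epsilon_0R]}(K_{2R})\big\|\le\e^{-cR}.
\]
\end{proposition}

\begin{proof}[Proof of Thm.~\ref{loc}]
Let $\psi\in\cH_\eta^{\rm fin}$. Then $\psi$ is a combination of eigenvectors of $K_{2R}$ with eigenvalues $K_{2R}(\eta)+O(1)$. Since $\epsilon(\eta)<\epsilon_0$, we have $\psi=P_R\one_{[0,3\epsilon_0R]}(K_{2R})\psi$ for $R$ large. Statement {\it i)} follows from Prop.~\ref{onescale} and the identity
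\begin{equation}\label{telescope}
\one-P_R=\sum_{n\ge0}(P_{2^{n+1}R}-P_{2^nR}).
\end{equation}

Under the assumption of {\it ii)}, $P_R$ has finite rank. By {\it i)} the orbit of $\psi$ is relatively compact, so $\psi$ lies in the pure point subspace by the RAGE theorem. As $\cH_\eta^{\rm fin}$ is dense, the spectrum is pure point. The vector $\one_{\{E\}}(H_\eta)\psi$ is the limit of the time averages of $\e^{\ii t(E-H_\eta)}\psi$, so it obeys the bound in {\it i)}. These vectors are dense in the eigenspace, and the Gram--Schmidt procedure gives the required basis.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thermal}]
Let $\nu_\beta$ be the product measure on configurations with $\nu_\beta\{\eta_{jp}=1\}=(1+\e^{\beta(E_j-\mu)})^{-1}$. Then $\omega_\beta$ is the average of the vector states of $\chi\otimes\Omega_\eta$, with $\eta$ distributed according to $\nu_\beta$ and $\chi$ uniform in an orthonormal basis of $\cc^d$.

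We take $\beta_0=4N/\epsilon_0$. For $\beta\ge\beta_0$, each pair $(j,p)$ contributes a factor at most $2$ to $\int\e^{\beta_0K_{2R}}\dd\nu_\beta$. Hence for $R$ large
\[
\nu_\beta\{K_{2R}>2\epsilon_0R\}\le2^{10NR}\e^{-8NR}\le\e^{-R}.
\]
The set $\mathcal G_R$ of all $\eta$ with $K_{2R'}(\eta)\le2\epsilon_0R'$ at every scale $R'\ge R$ thus has measure $1-O(\e^{-R})$.

Let $\eta\in\mathcal G_R$. The vector $U_R\,\chi\otimes\Omega_\eta$ lies in the range of $P_R$. Since $U_R$ has bounded degree, it also lies in the range of $\one_{[0,3\epsilon_0R']}(K_{2R'})$ for all $R'\ge R$, if $R$ is large. By Prop.~\ref{onescale}, (\ref{trunc}) and (\ref{telescope}),
\begin{equation}\label{unif}
\|(\one-P_R)\e^{-\ii tH_\eta}U\chi\otimes\Omega_\eta\|=O(\e^{-cR}),\quad\hbox{uniformly in }t,\ \chi\hbox{ and }\eta\in\mathcal G_R.
\end{equation}

If $j\notin J_R$, then $(n_j-n_j(\eta))P_R=0$, so
\[
\|(\tau^t(n_j)-n_j)\chi\otimes\Omega_\eta\|\le N\|(\one-P_R)\e^{-\ii tH_\eta}\chi\otimes\Omega_\eta\|.
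\]
We take $R<|x_j|\le2R$, use (\ref{unif}) for $U=\one$ and average over $\eta$ and $\chi$. This proves {\it i)}, with a smaller $c$.

For {\it ii)} we take $2R\le\min(|x|,|y|)<4R$. Let $O'$ be obtained from $O_{xy}$ by applying $\one-\Pi_R$ to $\delta_x$ and $\delta_y$. Then $\|O'-O_{xy}\|=O(\e^{-2\gamma R})$ by (\ref{proj}), and
\[
P_RO'P_R=\sum_{j\notin J_R}\varphi_j(x)\varphi_j(y)n_j(\eta)P_R=(\Omega_\eta|O'\Omega_\eta)P_R.
\]
The claim follows from (\ref{unif}) by averaging.

For {\it iii)}, let $F$ be one of the projections $\one_{\{0\}}(n_j)$, $\one_{\{N\}}(n_j)$. Then $\omega_\beta(F)$ is bounded below uniformly in $j$, and $\omega_\beta(FBF)=\omega_\beta(FB)$ for $B\in\gA$. Consider the two normal states $\omega_\beta(F\cdot F)/\omega_\beta(F)$. By {\it i)} and the Cauchy--Schwarz inequality, if $|x_j|$ is large, their values on $\tau^t(n_j)$ stay for all $t$ within $1/4$ of $0$ and of $N$ respectively. The two time averages cannot have the same limit.
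\end{proof}

\section{Squares of solutions}\label{squares}
For $E\in[-M,M]$ and a real sequence $w=(w_m)$ we define row vectors $U_m=U_m(E,w)\in\rr^2$ by
\[
U_0=(1,0),\quad U_1=(0,1),\quad U_{m+1}=(E-w_m)U_m-U_{m-1},
\]
and we set
\[
Z_m(E,w):=(U_{m,1}^2,\ U_{m,1}U_{m,2},\ U_{m,2}^2)\in\rr^3.
\]
If $S\subset[-M,M]$ has $k$ elements, $A_S(w)$ denotes the $4k\times3k$ matrix with rows $(Z_m(E,w))_{E\in S}$, $1\le m\le4k$. Identifying a vector of $\rr^{3k}$ with a family $q=(q_E)_{E\in S}$ of quadratic forms on $\rr^2$, we have
\[
(A_S(w)q)_m=\sum_{E\in S}q_E(U_m(E,w)).
\]
For $|w_m|\le M+3$, the norm of $A_S(w)$ and its Lipschitz constant with respect to the points of $S$ are at most $\e^{Ck}$.

\subsection{A special potential}
Let $w_m^*=M+3$ for $m\le2k$ and $w_m^*=-M-3$ for $m>2k$.

\begin{lemma}\label{special}
If $S$ is $R$-regular with $1\le k\le R$ elements, then $\|q\|\le\e^{C\Phi(k)}\|A_S(w^*)q\|$ for all $q$.
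\end{lemma}

\begin{proof}
Let $z_-(E)<-2$ and $z_+(E)>2$ solve $z_\pm+z_\pm^{-1}=E\pm(M+3)$. With $X=U_{2k}(E,w^*)$ and $Y=U_{2k+1}(E,w^*)$ we have
\[
U_{2k+m}(E,w^*)=\frac{z^m(Y-z^{-1}X)-z^{-m}(Y-zX)}{z-z^{-1}},
\]
where $z=z_-(E)$ for $1-2k\le m\le1$ and $z=z_+(E)$ for $0\le m\le2k$. On each of these two ranges of $2k+1$ integers, $(A_S(w^*)q)_{2k+m}$ is therefore a linear combination of the $m$-th powers of the $2k+1$ nodes
\[
1,\qquad z(E)^2\ \ (E\in S),\qquad z(E)^{-2}\ \ (E\in S).
\]
The coefficient of $z(E)^{\pm2m}$ is $(z-z^{-1})^{-2}q_E(Y-z^{\mp1}X)$.

The nodes lie in a fixed compact subset of $]0,\infty[$. The three groups are at distance at least $3/4$ from each other, and within a group the nodes attached to $E,E'$ are at distance at least $c|E-E'|$. By (\ref{vdm}), the Lagrange polynomials of the nodes have coefficients at most $\e^{C\Phi(k)}$. Inverting the two Vandermonde systems we get
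\[
|q_E(Y-tX)|\le\e^{C\Phi(k)}\|A_S(w^*)q\|\quad\hbox{for }t\in\{z_-(E),\,z_-(E)^{-1},\,z_+(E)\}.
\]
These three values of $t$ are bounded and at distance at least $1$ from each other. The same bound hence holds for the coefficients of $q_E$ in the basis $(X,Y)$. This basis has determinant $1$ and $\|X\|,\|Y\|\le\e^{Ck}$, which gives the lemma.
\end{proof}

\subsection{Random potentials}
\begin{proposition}\label{sing}
There exists $C_1$ with the following property. Let $S$ be a deterministic $R$-regular set with $1\le k\le R$ elements, and let $w_1,\dots,w_{4k}$ be i.i.d.\ with density $\rho$. Then with probability at least $1-\e^{-10\Phi(k)}$:
\begin{equation}\label{good}
\hbox{for all }\ell>0,\ A_S(w)\hbox{ has at most }C_1k\Phi(k)/\ell\hbox{ singular values less than }\e^{-\ell}.
\end{equation}
\end{proposition}

\begin{proof}
Each $U_m$ is affine in each $w_i$. Hence $f(w)=\det(A_S(w)^{\rm t}A_S(w))$ has degree at most $12k$ in each variable, and $f(w^*)\ge\e^{-Ck\Phi(k)}$ by Lemma~\ref{special}. We apply Lemma~\ref{cartan} with $t$ a large multiple of $k\Phi(k)$. Since $k\le\Phi(k)$, we obtain $f(w)\ge\e^{-Ck\Phi(k)}$, for a larger $C$, with the stated probability.

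If $m$ of the $3k$ singular values are less than $\e^{-\ell}$, then $f(w)\le\e^{-2m\ell+Ck^2}$. Comparing the two bounds gives (\ref{good}).
\end{proof}

\section{Small denominators}\label{denom}
For $0<s\le1$, let $\Sigma_R(s)$ be the set of maps $\sigma:J_{2R}\to\{-N,\dots,N\}$ such that
\[
\#\supp\sigma\le sR,\qquad\supp\sigma\not\subset J_R.
\]
In this section we prove the following theorem.

\begin{theorem}\label{sd}
For each $0<\alpha\le\gamma$ there exists $0<s\le1$, depending only on $\alpha,\rho,N$, with the following property. Let $\cC_R\subset\rr$ be random sets with at most $\e^{sR}$ elements, measurable with respect to $(v_x)_{|x|\le R}$. Then almost surely for $R$ large,
\[
\dist\Big(\sum_j\sigma_jE_j,\ \cC_R\Big)\ge\e^{-\alpha R}\quad\hbox{for all }\sigma\in\Sigma_R(s).
\]
\end{theorem}

Throughout the section $\Lambda=[-3R,3R]$. The eigenvalues of $h_\Lambda$, in increasing order, are real analytic functions of the potential. Derivatives of an eigenvalue always refer to these functions.

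\subsection{The Hessian of one eigenvalue}
Given $b\in\zz$, we read the potential to the right and to the left of the bond $(b,b+1)$:
\begin{equation}\label{wpm}
w_m^+=v_{b+m},\qquad w_m^-=v_{b+1-m},\qquad m\ge1.
\end{equation}

\begin{lemma}\label{hess1}
Assume that $\spec h_\Lambda$ is $R$-regular. Let $\lambda$ be an eigenvalue with real normalized eigenvector $\psi$, let $[b-4k,b+4k+1]\subset\Lambda$ and set $a=\psi(b)^2+\psi(b+1)^2$. Then there exists a $3\times3$ matrix $B$ with $ca\le\|B\|\le CR^4a$ such that for $1\le m,n\le4k$
\[
\big|\partial_{b+1-m}\partial_{b+n}\lambda-Z_m(\lambda,w^-)\,B\,Z_n(\lambda,w^+)^{\rm t}\big|\le\e^{Ck}a^2.
\]
\end{lemma}

\begin{proof}
Let $G=(h_\Lambda-\lambda)^{-1}(\one-|\psi)(\psi|)$ be the reduced resolvent. It is real symmetric and $\|G\|\le CR^4$. Second order perturbation theory gives
\begin{equation}\label{second}
\partial_x\partial_y\lambda=-2\psi(x)G(x,y)\psi(y).
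\end{equation}
Put $x=b+1-m$, $y=b+n$ and $U_m^\pm=U_m(\lambda,w^\pm)$. Then
\[
\psi(x)=U_m^-\cdot\psi^-,\quad\psi(y)=U_n^+\cdot\psi^+,\quad\hbox{for }\psi^-=(\psi(b+1),\psi(b)),\ \ \psi^+=(\psi(b),\psi(b+1)).
\]
In particular $\psi^2\le\e^{Ck}a$ on $[b-4k,b+4k+1]$.

We now solve the equation $(h_\Lambda-\lambda)G(\cdot,y)=\delta_y-\psi(y)\psi$ by recursion, treating the last term as an error. We write $\simeq$ for equality up to $\e^{Ck}a$. Since $y>b$, recursion to the left gives
\[
G(x,y)\simeq U_m^-\cdot\big(G(b+1,y),\,G(b,y)\big).
\]
Recursion to the right, applied to $G(\cdot,b+1)$ and $G(\cdot,b)$, gives
\[
G(b+1,y)\simeq U_n^+\cdot\big(G(b,b+1)-1,\,G(b+1,b+1)\big),\quad
G(b,y)\simeq U_n^+\cdot\big(G(b,b),\,G(b,b+1)\big),
\]
where the term $-1$ comes from $\delta_{b+1}$. Hence
\[
G(x,y)\simeq U_m^-\,T\,(U_n^+)^{\rm t},\qquad
T=\begin{pmatrix}G(b,b+1)-1&G(b+1,b+1)\\ G(b,b)&G(b,b+1)\end{pmatrix}.
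\]
The diagonal entries of $T$ differ by $1$, so $\frac12\le\|T\|\le CR^4$.

Let $B$ be the coefficient matrix of the biquadratic form
\[
(X,Y)\mapsto-2(X\cdot\psi^-)(XTY^{\rm t})(Y\cdot\psi^+).
\]
The error estimate follows from (\ref{second}). For polynomials of bounded degree in four variables, the norm of a product is comparable to the product of the norms, by compactness. Therefore $\|B\|$ is comparable to $a\|T\|$.
\end{proof}

\subsection{The Hessian of a combination of eigenvalues}
By Lemma~\ref{match} with $\ell=R$, the eigenpairs $(E_j^\Lambda,\varphi_j^\Lambda)$ are defined for all $j\in J_{2R}$ and are within $\e^{-2\gamma R}$ of $(E_j,\varphi_j)$.

\begin{proposition}\label{hess}
For each $\alpha>0$ there exists $s>0$, depending only on $\alpha,\rho,N$, such that almost surely for $R$ large the following holds. For each $\sigma\in\Sigma_R(s)$ there are distinct $x,y\in\Lambda\setminus[-R,R]$ with
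\[
\Big|\sum_j\sigma_j\,\partial_x\partial_yE_j^\Lambda\Big|\ge\e^{-\alpha R}.
\]
\end{proposition}

\begin{proof}
Let $D=\lceil\theta R\rceil$. The parameter $\theta\le1/4$ is chosen in Step 5, and then $s\le\theta/4$ is chosen in Step 3. The constants $c,C,C_i$ do not depend on $\theta$ or $s$.

\medskip
{\it Step 1: a good event.}
For an integer $R<X\le2R$ we set $I=[-3R,X+D]$ and $b=X+2D$, and define $w^\pm$ by (\ref{wpm}). The variables $w_m^\pm$, $m\le D$, are independent of $h_I$. We condition on $h_I$ and apply Prop.~\ref{sing} to every $R$-regular subset $S\subset\spec h_I$ with $1\le k\le D/4$ elements. For given $k$ there are at most $(7\e R/k)^k\le\e^{3\Phi(k)}$ such subsets. The probability that (\ref{good}) fails for some $X$, some $S$ and one of $w^\pm$ is thus at most
\[
2R\sum_{k=1}^R\e^{-7\Phi(k)}\le2R^{-5}.
\]
By the Borel--Cantelli lemma we may assume that no such failure occurs, and likewise for the potential reflected at the origin. We also assume the conclusions of Lemmas~\ref{regular} and \ref{match}. The rest of the proof is deterministic.

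\medskip
{\it Step 2: amplitudes.}
Let $\sigma\in\Sigma_R(s)$. After a reflection we may assume that $X:=\max\{x_j:j\in\supp\sigma\}>R$. We take $I$ and $b$ as in Step 1 and set
\[
a_j=\varphi_j^\Lambda(b)^2+\varphi_j^\Lambda(b+1)^2,\qquad a_*=\max_{j\in\supp\sigma}a_j.
\]
Then
\begin{equation}\label{amp}
\e^{-CD}\le a_*\le\e^{-\gamma D}.
\end{equation}
The upper bound follows from (\ref{tail}), since $b-x_j\ge2D$ on $\supp\sigma$. For the lower bound take $j\in\supp\sigma$ with $x_j=X$. By (\ref{tail}), at least half of the mass of $\varphi_j^\Lambda$ lies in $[X-D,X+D]$. Iterating the eigenvalue equation from $(b,b+1)$ shows that this mass is at most $\e^{CD}a_j$.

\medskip
{\it Step 3: choice of a precision.}
For $i\ge0$ let
\[
\ell_i=4^{-i}\gamma D,\qquad S_i=\{j\in\supp\sigma:a_j\ge a_*\e^{-\ell_i}\},\qquad k_i=\#S_i.
\]
Clearly $sR\ge k_0\ge k_1\ge\dots\ge1$. Let $C_2\ge2C_1$ be a large constant, fixed in Step 4. We claim that if $s$ is small, there exists $i$ with
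\begin{equation}\label{pigeon}
k_{i+1}>C_2k_i\Phi(k_i)/\ell_{i+1}.
\end{equation}
Otherwise, since $\Phi(k)\le2\sqrt{kR}$, the numbers $t_i=k_i/R$ satisfy
\[
t_{i+1}\le8C_2(\gamma\theta)^{-1}4^i\,t_i^{3/2}\quad\hbox{for all }i.
\]
If $8C_2(\gamma\theta)^{-1}\sqrt s\le1/16$, induction gives $t_i\le16^{-i}s$ for all $i$, which contradicts $k_i\ge1$.

We fix $i$ satisfying (\ref{pigeon}) and write $k=k_i$, $\ell=\ell_{i+1}$. Since $k_{i+1}\le k$, we have
\begin{equation}\label{ell}
C_2\Phi(k)<\ell,\qquad 4\ell=\ell_i\le\gamma D.
\end{equation}

\medskip
{\it Step 4: the rank inequality.}
Consider the $4k\times4k$ matrix
\[
\mathcal M_{mn}=\sum_j\sigma_j\,\partial_{b+1-m}\partial_{b+n}E_j^\Lambda.
\]
Since $4k\le D$, all sites involved lie in $\Lambda\setminus[-R,R]$, and Lemma~\ref{hess1} applies. Let $B_j$ be the matrix it associates to $E_j^\Lambda$, and set
\[
\mathcal B=\bigoplus_{j\in S_i}\sigma_jB_j,\qquad A_\pm=A_S(w^\pm)\ \hbox{ for }S=\{E_j^\Lambda:j\in S_i\}.
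\]
The indices in $\supp\sigma\setminus S_i$ have $a_j<a_*\e^{-4\ell}$. By (\ref{amp}) and (\ref{ell}), also $a_*^2\le a_*\e^{-4\ell}$. Absorbing powers of $R$ and $\e^k$ into $\e^{C\Phi(k)}$, we obtain
\begin{equation}\label{err}
\|\mathcal M-A_-\mathcal BA_+^{\rm t}\|\le\e^{C\Phi(k)}a_*\e^{-4\ell}.
\end{equation}

By Lemma~\ref{match}, the $E_j^I$, $j\in S_i$, are distinct eigenvalues of $h_I$, and $|E_j^I-E_j^\Lambda|\le2\e^{-2\gamma D}$. Replacing $E_j^\Lambda$ by $E_j^I$ changes $A_\pm$ by at most $\e^{Ck-2\gamma D}$. By (\ref{ell}) this is less than $\frac12\e^{-\ell}$ if $C_2$ is large. By Step 1, each of $A_\pm$ therefore has at most $C_1k\Phi(k)/\ell$ singular values less than $\frac12\e^{-\ell}$.

Let $\pi_\pm$ be the spectral projection of $A_\pm^{\rm t}A_\pm$ on $[\frac14\e^{-2\ell},\infty[$. By (\ref{pigeon}),
\[
{\rm rank}(\mathcal B-\pi_-\mathcal B\pi_+)\le2C_1k\Phi(k)/\ell<k_{i+1}.
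\]
On the other hand, each block of $\mathcal B$ with $j\in S_{i+1}$ has norm at least $ca_*\e^{-\ell}$. So $\mathcal B$ has at least $k_{i+1}$ singular values $\ge ca_*\e^{-\ell}$, and it follows that $\|\pi_-\mathcal B\pi_+\|\ge ca_*\e^{-\ell}$. Since $\pi_\pm=L_\pm A_\pm$ for matrices $L_\pm$ of norm at most $2\e^\ell$, we get
\begin{equation}\label{mainterm}
\|A_-\mathcal BA_+^{\rm t}\|\ge ca_*\e^{-3\ell}.
\end{equation}

The constants in (\ref{err}) and (\ref{mainterm}) do not depend on $C_2$. By (\ref{ell}) we can thus fix $C_2$ so large that
\[
\|\mathcal M\|\ge a_*\e^{-4\ell}\big(c\,\e^{\ell}-\e^{C\Phi(k)}\big)\ge4k\,a_*\e^{-4\ell}.
\]

\medskip
{\it Step 5: conclusion.}
Some entry of $\mathcal M$ has modulus at least $a_*\e^{-4\ell}$. By (\ref{amp}) and (\ref{ell}) this is at least $\e^{-C_3D}$ for a constant $C_3$. It suffices to choose $\theta$ with $2C_3\theta\le\alpha$.
\end{proof}

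\subsection{Proof of Thm.~\ref{sd}}
Set $\delta=2\e^{-\alpha R}$ and $\kappa=\e^{-\alpha R/6}$. Let $\lambda_1<\lambda_2<\cdots$ be the eigenvalues of $h_\Lambda$. We fix a deterministic vector $(\sigma'_n)$ with entries in $\{-N,\dots,N\}$, at most $sR$ of them nonzero, and set $F=\sum_n\sigma'_n\lambda_n$. We also fix distinct $x,y\in\Lambda\setminus[-R,R]$ and condition on all variables except $v_x,v_y$. This determines $\cC_R$. For $z\in\cC_R$, let $\mathcal E$ be the set of $(v_x,v_y)\in[-M,M]^2$ such that
\begin{equation}\label{bad}
\spec h_\Lambda\hbox{ is $R$-regular},\qquad|\partial_x\partial_yF|\ge\kappa,\qquad|F-z|\le\delta.
\end{equation}

We cover $[-M,M]^2$ by $Cr^{-2}$ squares of side $r=\kappa R^{-10}$ and consider a square meeting $\mathcal E$. On this square the eigenvalues are at distance at least $\frac12c_0R^{-4}$ from each other. By perturbation theory their third derivatives are at most $CR^8$, so those of $F$ are at most $CR^9$. Since
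\[
(\partial_x+\partial_y)^2-(\partial_x-\partial_y)^2=4\partial_x\partial_y,
\]
one of $|(\partial_x\pm\partial_y)^2F|$ is at least $2\kappa$ at some point of the square. It is then at least $\kappa$ on the whole square, once $R$ exceeds a constant.

If $|g''|\ge\kappa$ on an interval, the set $\{|g|\le\delta\}$ has length at most $C(\delta/\kappa)^{1/2}$. Applying this along lines of slope $\pm1$, we see that the part of $\mathcal E$ in the square has area at most $Cr(\delta/\kappa)^{1/2}$. As $\rho$ is bounded, the conditional probability of (\ref{bad}) is at most
\[
Cr^{-1}(\delta/\kappa)^{1/2}\le CR^{10}\e^{-\alpha R/4}.
\]
There are at most $(14\e N/s)^{sR}(7R)^2\e^{sR}$ choices of $\sigma',x,y,z$. For $s$ small the total probability is exponentially small in $R$. So almost surely for $R$ large, (\ref{bad}) holds for none of these choices.

We decrease $s$ so that Prop.~\ref{hess} holds with $\alpha/6$ in place of $\alpha$. For $\sigma\in\Sigma_R(s)$, the sum $\sum_j\sigma_jE_j^\Lambda$ is the value of one of the functions $F$, and the first two conditions in (\ref{bad}) hold for some $x,y$. Hence this sum is at distance more than $\delta$ from $\cC_R$. It differs from $\sum_j\sigma_jE_j$ by at most $NR\e^{-2\gamma R}\le\delta/2$, which proves the theorem. \qed

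\section{The estimate at one scale}\label{scale}
In this section we prove Prop.~\ref{onescale}. Constants $C'$ may also depend on $d,\mu,W$, but not on $\eta$ or $R$. We set $L=R/2$ and $I=[-R,R]$.

\subsection{Choice of the energy density}
The next lemma bounds the number of excitations by the energy, although there is no gap at the Fermi level.

\begin{lemma}\label{few}
For each $s'>0$ there exists $\epsilon_0>0$, depending only on $s',\rho,N$, such that almost surely for $R$ large the following holds. Let $S$ be $\spec h_I$ or $\{E_j:j\in J_{2R}\}$, and let $m_E\in\{0,\dots,N\}$ for $E\in S$. Then
\[
\sum_{E\in S}m_E|E-\mu|\le6\epsilon_0R\quad\hbox{implies}\quad\sum_{E\in S}m_E\le s'R.
\]
\end{lemma}

\begin{proof}
Fix $\theta>0$. By Lemmas~\ref{regular} and \ref{match}, for $R$ large at most $1+(3\theta/c_0)^{1/4}R$ points of $S$ lie in $[\mu-\theta,\mu+\theta]$. Hence
\[
\sum_Em_E\le N+N(3\theta/c_0)^{1/4}R+6\epsilon_0R/\theta.
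\]
We choose first $\theta$ and then $\epsilon_0$ small.
\end{proof}

Let $s$ be given by Thm.~\ref{sd} for $\alpha=\gamma/2$. We fix $0<s'\le s/2$ with $(3\e N/s')^{2s'}\le\e^{s/2}$, and take $\epsilon_0$ from Lemma~\ref{few}. These numbers depend only on $\rho$ and $N$.

\subsection{The spectrum of the interacting region}
Let $K^I$ be defined as $K_R$, but using all the eigenpairs of $h_I$. For $R$ large, $K^I+W$ is a matrix on $\cc^d$ tensored with the Fock space of $I$, and it depends only on $(v_x)_{|x|\le R}$.

\begin{lemma}\label{core}
Almost surely for $R$ large, each point of $\spec(K_L+W_L)$ is within $C'R\e^{-\gamma R}$ of $\spec(K^I+W)$.
\end{lemma}

\begin{proof}
We apply Lemma~\ref{match} to the indices $j\in J_L$, with $\ell=R/2$. Let $\gA_L$ be the full matrix algebra generated by $M_d(\cc)$ and the $a_p(\varphi_j)$, $j\in J_L$. The isometry $\varphi_j\mapsto\varphi_j^I$ induces a unital $*$-homomorphism $\iota$ from $\gA_L$ to the observables of $I$.

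The operator $\iota(W_L)$ is obtained from $W$ by replacing $\delta_x$ by $\sum_{j\in J_L}\varphi_j(x)\varphi_j^I$. By (\ref{proj}) and Lemma~\ref{match}, this vector is within $CR\e^{-\gamma R}$ of $\delta_x$. Moreover each term $(E_j-\mu)(n_j-n_j^{\rm F})$ is a Lipschitz function of $E_j$. If $K''$ is the part of $K^I$ coming from the eigenvectors of $h_I$ other than the $\varphi_j^I$, $j\in J_L$, we thus have
\[
\|K^I+W-\iota(K_L+W_L)-K''\|\le C'R\e^{-\gamma R}.
\]
The kernel of $K''$ is nonzero and invariant under $\iota(\gA_L)$. The algebra $\gA_L$ is simple, so it acts faithfully on this kernel. Hence the spectrum of $\iota(K_L+W_L)+K''$ contains that of $K_L+W_L$, and the lemma follows.
\end{proof}

We now define
\[
\cC_R:=\big\{\zeta'-\zeta+m\mu:\ \zeta,\zeta'\in\spec(K^I+W),\ \ \zeta,\zeta'\le5\epsilon_0R,\ \ m\in\zz,\ |m|\le NR\big\}
\]
if this set has at most $\e^{sR}$ elements, and $\cC_R:=\emptyset$ otherwise. These sets satisfy the hypotheses of Thm.~\ref{sd}.

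Almost surely the first case occurs for $R$ large. Indeed, by the min-max principle, $K^I+W$ has no more eigenvalues $\le5\epsilon_0R$ than $K^I$ has eigenvalues $\le6\epsilon_0R$. By Lemma~\ref{few} the latter number is at most $d(3\e N/s')^{s'R}$. So the set has at most $d^2(2NR+1)\e^{sR/2}$ elements.

\subsection{Proof of Prop.~\ref{onescale}}
We take $R$ so large that the conclusions of Thm.~\ref{sd} and of the two preceding subsections hold. None of them involves $\eta$. On $\cH_\eta$ we set
\[
H'=H_{0,\eta}+W_L,\qquad\tilde H=K_{2R}+W_L,\qquad
P=P_R\one_{]-\infty,4\epsilon_0R]}(\tilde H),\qquad Q=P_{2R}-P_R.
\]
The operator $W_L$ commutes with $n_j$ for $j\notin J_L$, and $H'=\tilde H-K_{2R}(\eta)$ on the range of $P_{2R}$. Hence $P$ and $Q$ commute with $H'$. Since $\tilde H$ belongs to a finite dimensional algebra, $H'$ has finite spectrum on their ranges.

\medskip
{\it Step 1: separation of the spectra.}
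Let $z$ and $z'$ be eigenvalues of $\tilde H$ on the ranges of $P$ and $Q$ respectively. We claim that
\begin{equation}\label{gap}
|z-z'|\ge\tfrac12\e^{-\gamma R/2}.
\end{equation}
We may assume $z'\le4\epsilon_0R+1$. Diagonalizing simultaneously $K_L+W_L$ and the $n_j$, $j\in J_{2R}\setminus J_L$, we can write
\[
z=\zeta+\sum_{j\in J_{2R}\setminus J_L}(E_j-\mu)(m_j-n_j^{\rm F}),\qquad
z'=\zeta'+\sum_{j\in J_{2R}\setminus J_L}(E_j-\mu)(m'_j-n_j^{\rm F}),
\]
with $\zeta,\zeta'\in\spec(K_L+W_L)$ and $m_j,m'_j\in\{0,\dots,N\}$. All terms of the two sums are nonnegative, and $\zeta,\zeta'\ge-C'$. Therefore $\zeta,\zeta'\le4\epsilon_0R+1$, and both sums are at most $5\epsilon_0R$.

Let $\sigma_j=m_j-m'_j$, extended by zero to $J_L$. By Lemma~\ref{few}, $\sigma$ has at most $2s'R\le sR$ nonzero entries. By the definition of $P$ and $Q$, we have $m_j=n_j(\eta)$ for all $j\in J_{2R}\setminus J_R$, while $m'_j\ne n_j(\eta)$ for at least one such $j$. Thus $\sigma\in\Sigma_R(s)$. Finally
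\[
z-z'=\sum_j\sigma_jE_j-\Big(\zeta'-\zeta+\mu\sum_j\sigma_j\Big),
\]
and by Lemma~\ref{core} the expression in parentheses is within $C'R\e^{-\gamma R}$ of $\cC_R$. Thm.~\ref{sd} now gives (\ref{gap}).

By (\ref{trunc}), $\|H_\eta-H'\|=\|W-W_L\|\le C'\e^{-\gamma R}$. Hence Lemma~\ref{twoproj} yields
\begin{equation}\label{low}
\sup_{t\in\rr}\|Q\e^{-\ii tH_\eta}P\|\le C'\e^{-\gamma R/2}.
\end{equation}

\medskip
{\it Step 2: high energies.}
For $f$ in the range of $\Pi_L$, conjugation by $\e^{uK_{2R}}$ maps $a_p^*(f)$ to $a_p^*(\e^{u(h-\mu)}f)$ and $a_p(f)$ to $a_p(\e^{-u(h-\mu)}f)$. Hence $W_L(u):=\e^{uK_{2R}}W_L\e^{-uK_{2R}}$ has norm at most $C'$ for $0\le u\le1$. The function $Y(u)=\e^{u\tilde H}\e^{-uK_{2R}}$ solves $Y'(u)=Y(u)W_L(u)$, so $\|Y(1)\|\le C'$ by Gronwall's inequality. Therefore
\begin{equation}\label{high}
\big\|\one_{]4\epsilon_0R,\infty[}(\tilde H)\one_{[0,3\epsilon_0R]}(K_{2R})\big\|\le\e^{-4\epsilon_0R}\|Y(1)\|\e^{3\epsilon_0R}\le C'\e^{-\epsilon_0R}.
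\end{equation}
Writing $P_R=P+P_R\one_{]4\epsilon_0R,\infty[}(\tilde H)$ and combining (\ref{low}) with (\ref{high}), we obtain the proposition for any $0<c<\min(\gamma/2,\epsilon_0)$. \qed

\appendix
\section{Proofs of the preparatory lemmas}\label{app}
\subsection{Proof of Lemma~\ref{regular}}
Each $I\in\mathcal I_R$ has at most $7R$ sites. Let $1\le m\le7R$ and $\theta=c_0(m/R)^4$, with $c_0\le7^{-4}$. There is a family of at most $C/\theta$ intervals of length $2\theta$ such that each subset of $[-M,M]$ of diameter less than $\theta$ lies in one of them. By Thm.~\ref{known} {\it ii)}, the probability that some $m+1$ eigenvalues of $h_I$ have diameter less than $\theta$ is at most
\[
C\theta^{-1}\big(C_4c_0(m/R)^3\big)^{m+1},
\]
where $C_4$ is independent of $c_0$. If $7^3C_4c_0\le\frac12$, this is at most $C2^{-m}(m/R)^2$. Summing over $m$ and over the $O(R)$ intervals in $\mathcal I_R$ gives $O(R^{-1})$. This is summable over the powers of $2$, and we apply the Borel--Cantelli lemma. \qed

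\subsection{Proof of Lemma~\ref{match}}
By (\ref{tail}), the vector $u=\one_I\varphi_j$ satisfies $\|u-\varphi_j\|\le\e^{-3\gamma\ell}$ and $\|(h_I-E_j)u\|\le2\e^{-3\gamma\ell}$. So $h_I$ has an eigenvalue $E_j^I$ within $3\e^{-3\gamma\ell}$ of $E_j$. By Lemma~\ref{regular} all other eigenvalues are at distance at least $\frac12c_0R^{-4}$ from $E_j$. The component of $u$ orthogonal to the corresponding eigenvector therefore has norm at most $CR^4\e^{-3\gamma\ell}$. With the right sign for $\varphi_j^I$, this gives the estimate. The $E_j^I$ are distinct because the $\varphi_j$ are orthonormal and the spectrum of $h_I$ is simple. \qed

\subsection{Proof of Lemma~\ref{cartan}}
For $n=1$, let $z_i$ be the complex roots of $f$, of which there are at most $q$. For $w\in\supp\rho$ we have
\[
|f(w^*)/f(w)|\le\prod_i\big(1+C|w-z_i|^{-1}\big).
\]
By H\"older's inequality and the boundedness of $\rho$,
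\[
\EE|f(w^*)/f(w)|^{1/(2q)}\le\sup_{z\in\cc}\EE\big(1+C|w-z|^{-1}\big)^{1/2}\le C.
\]
For general $n$ we integrate over one variable at a time, replacing $w_i$ by $w_i^*$ at the cost of a factor $C$. This gives $\EE|f(w^*)/f(w)|^{1/(2q)}\le C^n$, and we conclude by Markov's inequality. \qed

\subsection{Proof of Lemma~\ref{twoproj}}
Let $F$ be the spectral projection of $H$ on the open $\delta/2$-neighborhood of the spectrum of $H'$ on the range of $P$. Fix a Schwartz function $g$ with $\int g=1$ and $\int g(u)\e^{\ii uz}\dd u=0$ for $|z|\ge\frac12$. Decomposing $P$ into eigenprojections of $H'$, we see that
\[
\int g(u)\,(\one-F)\e^{\ii uH/\delta}\e^{-\ii uH'/\delta}P\,\dd u=0.
\]
By Duhamel's formula $\|\e^{\ii uH/\delta}\e^{-\ii uH'/\delta}-\one\|\le|u|\,\|V\|/\delta$, so $\|(\one-F)P\|\le C\|V\|/\delta$. The same argument gives $\|FQ\|\le C\|V\|/\delta$. The lemma follows from
\[
Q\e^{-\ii tH}P=QF\e^{-\ii tH}P+Q\e^{-\ii tH}(\one-F)P.
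\]
\qed

\end{document}
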